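\documentclass[10pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{\normalfont\scshape Geometry of measures with density\\ for polynomial norms and analytic kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

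\begin{document}
\maketitle

\paragraph*{Abstract}
We prove Preiss's rectifiability theorem, in every dimension and codimension, for all polynomial norms on $\R^n$, and in particular for $\ell^p_n$ with $p$ even. The balls need not be curved, or even convex. The result follows from a density theorem for arbitrary analytic kernels, in which the limit is only required along a geometric sequence of scales.

\section{Introduction}

The mass that a measure gives to small Euclidean balls decides whether it is rectifiable:

\begin{theorem}[Preiss, \cite{Preiss}]\label{preiss}
Let $\alpha>0$ and let $\phi$ be a non-zero Radon measure on $\R^n$. Assume that the limit
$$\lim_{r\to0}r^{-\alpha}\phi(U_r(x))$$
exists and is positive and finite for $\phi$-almost every $x$, where $U_r(x)$ denotes the Euclidean ball. Then $\alpha$ is an integer $m$ and $\phi$ is $m$-rectifiable: it is absolutely continuous with respect to $\HH^m$ and it is carried by countably many Lipschitz images of $\R^m$.
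\end{theorem}

The integrality of $\alpha$ is due to J. Marstrand \cite{Marstrand64}. To obtain rectifiability, D. Preiss expands the Gaussian moments of uniform measures. He shows that a uniform measure which is nearly flat at infinity is flat, deduces that all tangents of $\phi$ are flat, and concludes with the criterion of Marstrand and P. Mattila \cite{Marstrand61,Mattila75}. The scalar product is essential in these computations. Whether the theorem holds for the balls of other norms is a long-standing problem, see \cite[Chapter 10]{DeLellis} and the introduction of \cite{DelNinMerlo}.

The literature on this problem is short. A. Lorent proved that locally $2$-uniform measures in $\ell^\infty_3$ are rectifiable \cite{Lorent03}, and he obtained the integrality of $\alpha\le2$ for polyhedral norms \cite{Lorent07}. G. Del Nin and A. Merlo proved the integrality of $\alpha$ for every norm in the plane \cite{DelNinMerlo}. The preprint \cite{Wilson} by B. Wilson treats Hausdorff measures of density one in strictly convex spaces, and \cite{CGTW} extends Theorem \ref{preiss} to ellipsoids that vary with the point. A. Pigati has recently shortened the Euclidean proof by means of the heat semigroup \cite{Pigati}. None of these works gives Theorem \ref{preiss} for the balls of $\ell^4_n$.

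Our starting point is Merlo's work on the Heisenberg groups \cite{Merlo}, which together with \cite{MerloMM} settles the codimension one case for the Kor\'anyi norm; see \cite{MMP} for the parabolic space. The fourth power of that norm is a polynomial. Merlo polarises this polynomial, builds moments from the polarisation, and lets the scale tend to infinity to produce a quadric containing the support of any uniform measure. The quadric then controls the holes of the support and the tangent at infinity. We carry this idea to normed spaces.

A \emph{polynomial gauge} on $\R^n$ is a function $\|x\|=P(x)^{1/d}$, where $P$ is a homogeneous polynomial of degree $d\geq 2$ which is positive outside the origin. If it is convex we call it a \emph{polynomial norm}. The $\ell^p$ norms and the Schatten $p$-norms with $p$ even are examples. We write $B_r(x)=\{y:\|y-x\|\le r\}$, and we let $\Theta_*^\alpha(\phi,x)$ and $\Theta^{*\alpha}(\phi,x)$ be the lower and upper limits of $r^{-\alpha}\phi(B_r(x))$ as $r\to0$.

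\begin{theorem}\label{main}
For every polynomial gauge on $\R^n$ and every $\alpha>0$ there is an $\epsilon>0$ with the following property. If $\phi$ is a non-zero Radon measure and
$$0<\Theta^{*\alpha}(\phi,x)\le(1+\epsilon)\Theta^\alpha_*(\phi,x)<\infty\qquad\text{for $\phi$-almost every }x,$$
then $\alpha$ is an integer and $\phi$ is $\alpha$-rectifiable. In particular, Theorem \ref{preiss} holds for the balls of every polynomial gauge.
\end{theorem}

When the density exists, the integrality of $\alpha$ is a known consequence of the method of B. Kirchheim and Preiss \cite{KP}, as observed in \cite{Merlo}. The new assertion is rectifiability. Because of the margin $\epsilon$, it persists under perturbations of the norm.

\begin{corollary}\label{generic}
There is an open and dense set of norms on $\R^n$ such that, for each of them and each integer $m\geq1$, Radon measures with positive and finite $m$-density almost everywhere are $m$-rectifiable. This set contains the $\ell^p$ norm for all $p$ in a neighbourhood of the positive even integers.
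\end{corollary}

The gauge enters the proof only through the analytic function $e^{-P}$, and any other analytic kernel works equally well. We say that $\psi:\R^n\to[0,\infty)$ is \emph{admissible} if $\psi(0)>0$ and $\psi$ extends holomorphically to a strip $\{z\in\mathbb{C}^n:|\mathrm{Im}\,z|<a\}$ on which $|\psi(z)|\le C(1+|z|)^{-n-1}$. The function $e^{-P}$ and the Poisson kernel are admissible. No symmetry or monotonicity is required. We set
$$D^\phi_s(x):=\frac1{s^{\alpha}}\int\psi\Big(\frac{y-x}{s}\Big)\,d\phi(y).$$

\begin{theorem}\label{kernel}
For every admissible $\psi$, every $\alpha>0$ and every $\Lambda>1$ there is an $\epsilon>0$ with the following property. Let $r_k\downarrow0$ satisfy $r_k\le\Lambda r_{k+1}$, and let $\phi$ be a non-zero finite Borel measure such that
$$0<\limsup_{k\to\infty}D^\phi_{r_k}(x)\le(1+\epsilon)\liminf_{k\to\infty}D^\phi_{r_k}(x)<\infty\qquad\text{for $\phi$-almost every }x.$$
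Then $\alpha$ is an integer and $\phi$ is $\alpha$-rectifiable.
\end{theorem}

Thus the heat or the Poisson extension of a measure detects rectifiability along the scales $2^{-k}$ alone. This is false for balls and for smooth kernels, see Remark \ref{sharp}. Our method does not reach norms such as $\ell^1$, $\ell^\infty$ or $\ell^p$ for general $p$, which carry no analytic radial kernel.

We now describe the proof. Two features of the Euclidean and Heisenberg arguments are lost here. First, the quadric may be trivial. In $\ell^4_n$, if $\mu$ is a flat measure on a coordinate plane and $z$ is orthogonal to that plane, then $D^\mu_s(z)$ is a multiple of $\exp(-\|z\|^4/s^4)$, whose expansion has no terms of order one or two. Secondly, we do not know whether flat measures are isolated among uniform cones. We therefore use moments of all orders, and we replace the search for a gap by a parity argument.

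In Section \ref{s:cycles} we show that the support of a uniform measure is an analytic set. Hence its proper projections onto $\R^m$ have a degree modulo $2$. In Section \ref{s:infinity} we read the expansion of the moments modulo the ideal of all polynomials that vanish on the support. This gives:

\begin{theorem}\label{T:infinity}
Every uniform measure has a unique tangent at infinity. Its support is the common zero set of the leading forms of the polynomials that vanish on the support of the measure.
\end{theorem}

If $\phi$ has a purely unrectifiable part, the Besicovitch--Federer theorem provides a projection under which this part is null, and so the projection has many holes. The idea of looking inside these holes goes back to \cite{Marstrand61,Mattila75}. In Section \ref{s:holes} we blow up at a well chosen hole and obtain a uniform measure that we call \emph{perforated}. Its projection omits a ball, although its tangent at infinity covers some open set exactly once. The core of the paper is Section \ref{s:none}, where we prove:

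\begin{theorem}\label{T:none}
Perforated measures do not exist.
\end{theorem}

By parity, a perforated measure has holes arbitrarily far away, and blowing up at them gives new perforated measures. The ideal of the support can only grow in size along this process, so we may assume that it has stopped growing. This forces the Zariski closure of the support to be a cylinder over an $m$-plane, and then an average along the plane shows that the measure is flat. Section \ref{s:conclusions} deduces the results stated above. Appendix \ref{s:algebra} collects the elementary algebra that we need. The proof does not use Theorem \ref{preiss}.

\section*{Notation}

\begin{tabular}{lp{0.78\textwidth}}
$|\cdot|$, $U_r(x)$ & Euclidean norm and open Euclidean ball; $U_r=U_r(0)$,\\
$\phi_{x,r}$ & the rescaled measure $A\mapsto r^{-\alpha}\phi(x+rA)$,\\
$\rightharpoonup$ & weak convergence of Radon measures,\\
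$E_j\to E$ & locally uniform convergence of $\dist(\cdot,E_j)$ to $\dist(\cdot,E)$,\\
$\mu_V$, $\mu_\infty$ & flat measure on the plane $V$; tangent at infinity of $\mu$,\\
$\PP_k$, $\PP_{\le k}$ & real polynomials that are homogeneous of degree $k$; of degree at most $k$,\\
$\I(\mu)$ & ideal of the real polynomials that vanish on $\supp\mu$,\\
$Z(\J)$ & real zero set of the ideal $\J$.
\end{tabular}

\medskip
\noindent Subsequences are not relabelled. The letters $c,C$ denote positive constants that may change from line to line.

\section{Preliminaries}

Throughout Sections 2--6 we fix an admissible kernel $\psi$, a number $\Lambda>1$ and an exponent $0<\alpha<n$. In this section constants depend only on these data and on $n$.

\subsection{Averages and uniform measures}

\begin{lemma}\label{growth}
Let $\phi,\phi_j$ be Radon measures.
\begin{enumerate}[label=(\roman*)]
\item We have $\phi(U_{cs}(x))\le Cs^\alpha D^\phi_s(x)$.
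\item If $\phi(U_r(x))\le Ar^\alpha$ for all $r>0$, then for $M\ge1$ the set $\{y:|y-x|\ge Ms\}$ contributes at most $CAM^{\alpha-n-1}$ to $D^\phi_s(x)$.
\item If $\phi_j\rightharpoonup\phi$, $\phi_j(U_r)\le A(1+r)^\alpha$ for all $r$, and $s_j\to s>0$, then $D^{\phi_j}_{s_j}\to D^\phi_s$ locally uniformly in a complex strip around $\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) holds because $\psi\ge c$ on $U_c$. Item (ii) follows by summing the bound on $\psi$ over dyadic annuli. The same estimate holds at complex points, and it makes the tails in (iii) uniformly small.
\end{proof}

\begin{definition}
Let $\mu$ be a Radon measure. A number $s>0$ is an \emph{exact scale} for $\mu$ if $D^\mu_s=1$ on $\supp\mu$. We say that $\mu$ is \emph{uniform} if $\mu\neq0$ and every interval $[r,\Lambda r]$, $r>0$, contains an exact scale.
\end{definition}

If $\mu$ is uniform, so is $\mu_{x,r}$ for all $x\in\R^n$ and $r>0$.

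\begin{proposition}\label{basic}
Let $\mu$ be uniform.
\begin{enumerate}[label=(\roman*)]
\item We have $\mu(U_r(x))\le Cr^\alpha$ for all $x$, and $\mu(U_r(x))\ge cr^\alpha$ for $x\in\supp\mu$.
\item The function $D^\mu_s$ is real analytic and $|\nabla^kD^\mu_s|\le C_ks^{-k}$ on $\R^n$.
\item If $x\notin\supp\mu$, then $D^\mu_s(x)\to0$ as $s\to0$.
\end{enumerate}
Moreover, a sequence of uniform measures $\mu_j$ whose supports meet a fixed ball has a subsequence converging to a uniform measure $\nu$, and $\supp\mu_j\to\supp\nu$ along it.
\end{proposition}

\begin{proof}
The upper bound in (i) follows from Lemma \ref{growth}(i) at an exact scale comparable to $r$. Now fix $M$ so that the contribution in Lemma \ref{growth}(ii) is at most $1/2$. An exact scale $s\in[r/(\Lambda M),r/M]$ gives $1/2\le\|\psi\|_\infty s^{-\alpha}\mu(U_r(x))$, which is the lower bound. The function $D^\mu_s$ is holomorphic and bounded by $C$ on $\{|\mathrm{Im}\,z|<as\}$, so (ii) follows from the Cauchy estimates. Item (iii) is Lemma \ref{growth}(ii) with $M=\dist(x,\supp\mu)/s$. Finally, (i) gives the compactness and the convergence of the supports. By Lemma \ref{growth}(iii), a positive limit of exact scales of the $\mu_j$ is exact for $\nu$.
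\end{proof}

\begin{definition}
A \emph{blowup family} is a non-empty set $\K$ of uniform measures that is closed under all the maps $\mu\mapsto\mu_{x,r}$ and under non-zero weak limits.
\end{definition}

\subsection{Ideals and leading forms}

For an ideal $\J$ of real polynomials let $\J_{\le k}:=\J\cap\PP_{\le k}$. Let $\J^*_k\subseteq\PP_k$ be the space of the degree $k$ parts of the elements of $\J_{\le k}$. Then $\J^*:=\bigoplus_k\J^*_k$ is a homogeneous ideal, the \emph{ideal of leading forms}, and
\begin{equation}\label{dim}
\dim\J_{\le k}=\sum_{i\le k}\dim\J_i^*.
\end{equation}
We put $\J_{p,r}:=\{q(p+r\,\cdot):q\in\J\}$. This ideal has the same leading forms as $\J$, and $\I(\mu_{p,r})=\I(\mu)_{p,r}$. We also set
$$h_\mu(k):=\dim\I(\mu)_{\le k},$$
and we order these functions pointwise.

\section{The supports of uniform measures are analytic cycles}\label{s:cycles}

In this section we describe the local structure of uniform measures and the way they project. The first proposition adapts the argument of \cite{KP}. For a linear subspace $V$ of dimension $m$ we set
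$$\theta(V):=\Big(\int_V\psi\,d\HH^m\Big)^{-1},\qquad\mu_V:=\theta(V)\,\HH^m\llcorner V.$$
The function $\theta$ is continuous and positive on the Grassmannian.

\begin{proposition}\label{analytic}
If $\mu$ is uniform, then $\alpha$ is an integer $m$ and $\Sigma:=\supp\mu$ is a real analytic set. Outside a closed set of dimension at most $m-1$, the set $\Sigma$ is an $m$-dimensional analytic submanifold $\Sigma^\circ$, and
$$d\mu(y)=\theta(T_y\Sigma^\circ)\,d\HH^m\llcorner\Sigma^\circ(y).$$
In particular:
\begin{enumerate}[label=(\roman*)]
\item $\mu$ is determined by its support;
\item $\mu_{y,r}\rightharpoonup\mu_{T_y\Sigma^\circ}$ as $r\to0$, for every $y\in\Sigma^\circ$;
\item if $\Sigma$ lies in an affine $m$-plane, then it is the whole plane.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{basic}(iii), $\Sigma$ is the common zero set of the analytic functions $D^\mu_s-1$, with $s$ exact. The ring of real analytic functions near a compact cube is Noetherian \cite{Frisch}, so on each cube finitely many of these functions suffice. Thus $\Sigma$ is analytic, and it has a locally finite stratification by analytic submanifolds \cite{BM}.

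By Proposition \ref{basic}(i), $\mu$ is comparable to $\HH^\alpha\llcorner\Sigma$. Hence the largest dimension of a stratum is $\alpha$, which is therefore an integer $m$. Let $\Sigma^\circ$ be the union of the $m$-dimensional strata. Then $\mu=g\,\HH^m\llcorner\Sigma^\circ$ for some function $g$. At a Lebesgue point $y$ of $g$, the measures $\mu_{y,r}$ converge to $g(y)\HH^m\llcorner T_y\Sigma^\circ$. This limit is uniform, so $g(y)=\theta(T_y\Sigma^\circ)$. Items (i) and (ii) follow. In case (iii), $\Sigma$ has interior points in the plane, so the functions $D^\mu_s-1$ with $s$ exact vanish on all of it.
\end{proof}

\textbf{From now until the end of Section \ref{s:none} we assume that $\alpha=m$ is an integer.} Let $\pi$ be an orthogonal projection onto an $m$-plane, which we identify with $\R^m\subset\R^n$. For an $m$-plane $V$ let
$$\rho(V):=\theta(V)/|\det(\pi|_V)|\in(0,\infty].$$
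When $\rho(V)$ is finite we have $\pi_\#\mu_V=\rho(V)\LL^m$.

\begin{proposition}\label{parity}
Let $\mu$ be uniform, $\Sigma=\supp\mu$, and assume that $\pi_\#\mu$ is locally finite. Then $\pi$ is proper on $\Sigma$, and there is an open set $O\subseteq\R^m$ of full measure such that:
\begin{enumerate}[label=(\roman*)]
\item near each point of $O$, the part of $\Sigma$ lying above is a finite, possibly empty, union of disjoint analytic graphs;
\item on $O$ the measure $\pi_\#\mu$ has the continuous density $x\mapsto\sum_{y\in\Sigma\cap\pi^{-1}(x)}\rho(T_y\Sigma^\circ)$;
\item the parity of the number of points of $\Sigma\cap\pi^{-1}(x)$ is the same for all $x\in O$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\Sigma$ were unbounded above a bounded set, Proposition \ref{basic}(i) would give infinitely many disjoint balls of mass at least $c$ above a slightly larger set. So $\pi|_\Sigma$ is proper.

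Let $O$ be the complement of the image of the closed set formed by $\Sigma\setminus\Sigma^\circ$ and the critical points of $\pi|_{\Sigma^\circ}$. It is open by properness, and it has full measure by the area formula. Items (i) and (ii) follow from the inverse function theorem and Proposition \ref{analytic}.

By the theorem of Borel and Haefliger \cite{BH}, a closed real analytic set of dimension $m$ has a fundamental class in the $m$-th homology group with closed supports and coefficients in $\mathbb{Z}_2$. This class restricts to the generator at each point of $\Sigma^\circ$. Its image under the proper map $\pi$ is a multiple of the fundamental class of $\R^m$. By (i), near any $x\in O$ this multiple is the number of points of the fibre modulo $2$.
\end{proof}

\section{The tangent at infinity is an algebraic cone}\label{s:infinity}

This section proves Theorem \ref{T:infinity} and describes how the ideal of the support behaves under blowups. To see the link with \cite{Merlo}, take $\psi=e^{-P}$ and consider the polarisation $2\mathcal{V}(x,y):=P(x)+P(y)-P(y-x)$. Then
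$$D^\mu_s(x)=e^{-P(x)/s^d}\sum_{k\ge0}\frac{s^{-m-kd}}{k!}\int\big(2\mathcal{V}(x,y)\big)^ke^{-P(y)/s^d}\,d\mu(y),$$
and the terms of the series are the analogues of Merlo's moments. His quadric comes from the Taylor coefficients of $D^\mu_s$ of homogeneous degree at most two. We keep all the coefficients.

\begin{proposition}\label{infinity}
Let $\mu$ be uniform. As $R\to\infty$, the measures $\mu_{0,R}$ converge to a uniform measure $\mu_\infty$, and $\supp\mu_\infty=Z(\I(\mu)^*)$.
\end{proposition}

\begin{proof}
Write $\I=\I(\mu)$ and suppose that $\mu_{0,R_j}\rightharpoonup\nu$ with $R_j\to\infty$. By compactness and Proposition \ref{analytic}(i), it is enough to show that $\supp\nu=Z(\I^*)$. If $q\in\I$ has degree $k$, then $R_j^{-k}q(R_j\,\cdot)$ converges to the leading form of $q$, which therefore vanishes on $\supp\nu$. This is one inclusion.

For the other, fix $r>0$ and choose exact scales $s_j\in[r,\Lambda r]$ for $\mu_{0,R_j}$. Along a subsequence $s_j\to s$, and
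$$g_j:=D^{\mu_{0,R_j}}_{s_j}-1\longrightarrow g:=D^\nu_s-1$$
uniformly in a complex neighbourhood of $0$. Hence the homogeneous Taylor components $g_{j,k}\in\PP_k$ of $g_j$ at $0$ converge to the components $g_k$ of $g$.

Fix $k$. For $y\in\supp\mu$ we have $g_j(y/R_j)=0$, and Taylor's formula gives
$$q_j(y):=\sum_{i\le k}R_j^{k-i}g_{j,i}(y)=O(|y|^{k+1}/R_j).$$
Evaluations at points of $\supp\mu$ separate the elements of the finite-dimensional space $\PP_{\le k}/\I_{\le k}$. So the class of $q_j$ in this space tends to $0$. Taking the part of degree $k$ induces a linear map $\PP_{\le k}/\I_{\le k}\to\PP_k/\I^*_k$, which sends the class of $q_j$ to that of $g_{j,k}$. We conclude that $g_k\in\I^*_k$.

Now let $x\in Z(\I^*)$. The function $t\mapsto g(tx)$ is analytic on $\R$ and its Taylor series at $0$ vanishes. Hence $D^\nu_s(x)=1$. Since $s\le\Lambda r$ is arbitrarily small, Proposition \ref{basic}(iii) gives $x\in\supp\nu$.
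\end{proof}

In particular $\supp\mu_\infty$ is a cone, and $\mu_\infty$ does not change when $\mu$ is translated.

\begin{proposition}\label{hilbert}
Let $\mu$ be uniform and suppose that $\mu_{p_j,r_j}\rightharpoonup\nu\ne0$. Then $h_\nu\ge h_\mu$. If $h_\nu=h_\mu$, then $\I(\nu)^*=\I(\mu)^*$, and for every $k$ the spaces $\I(\mu_{p_j,r_j})_{\le k}$ converge to $\I(\nu)_{\le k}$ in the Grassmannian of $\PP_{\le k}$.
\end{proposition}

\begin{proof}
The spaces $\I(\mu_{p_j,r_j})_{\le k}$ have dimension $h_\mu(k)$. Since the supports converge, every limit point of these spaces is contained in $\I(\nu)_{\le k}$. This gives the inequality, and also the convergence when equality holds. In that case every element of $\I(\nu)_{\le k}$ is a limit of polynomials whose degree $k$ part lies in $\I(\mu)^*_k$. So $\I(\nu)_k^*\subseteq\I(\mu)_k^*$, and the two spaces have the same dimension by \eqref{dim}.
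\end{proof}

\section{Holes in the projections pass to the blowups}\label{s:holes}

\textbf{In this section and the next we fix a blowup family $\K$ and a projection $\pi$ such that}
$$\rho_*:=\min\{\rho(V):\mu_V\in\K\}<\infty.$$
The minimum exists because $\K$ is closed and the Grassmannian is compact. We first introduce perforated measures. We then prove Theorem \ref{selection}, which produces them and which will be applied both to measures with density and to perforated measures themselves.

\subsection{Perforated measures}

\begin{definition}\label{perforated}
A measure $\mu\in\K$ is \emph{perforated} if:
\begin{enumerate}[label=(\alph*)]
\item $\sup_{R\ge1}R^{-m}\pi_\#\mu(U_R)<\infty$;
\item $\pi(\supp\mu)\ne\R^m$;
\item there are a non-empty open set $W\subseteq\pi(\supp\mu_\infty)$ and a $\lambda<2\rho_*$ such that $\pi_\#\mu_\infty\le\lambda\LL^m$ on $W$.
\end{enumerate}
\end{definition}

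Translates of perforated measures are perforated.

\begin{lemma}\label{double}
If $\mu\in\K$ satisfies (a), then $\pi_\#\mu_\infty$ is locally finite and $|y|\le C(1+|\pi y|)$ on $\supp\mu$. If $\mu$ also satisfies (b), then the density of $\pi_\#\mu$ is at least $2\rho_*$ almost everywhere on the closed set $\pi(\supp\mu)$.
\end{lemma}

\begin{proof}
Condition (a) passes to $\mu_\infty$ by lower semicontinuity. By Proposition \ref{parity}, $\pi$ is proper on the cone $\supp\mu_\infty$, so this cone meets $\ker\pi$ only at $0$. Together with the properness of $\pi$ on $\supp\mu$, this gives the bound on $|y|$.

Under (b), the fibres above some open set are empty. Hence all fibres above $O$ are even, and the non-empty ones have at least two points. By Proposition \ref{analytic}(ii), the flat measure on each tangent plane of $\supp\mu$ belongs to $\K$. So each point of the fibre contributes at least $\rho_*$ to the density.
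\end{proof}

\subsection{Selection of a hole}

Let $Q\subset\R^m$ be a half-open cube, and let $3Q$ be the concentric open cube with three times its side.

\begin{definition}\label{test}
Let $\sigma_j$ be Radon measures on $\R^n$, and let $E_j\subset\R^n$ be closed sets with closed projections. We call $(\sigma_j,E_j)$ a \emph{test sequence over $Q$} if:
\begin{enumerate}[label=(S\arabic*)]
\item $\sup_j\pi_\#\sigma_j(3Q)<\infty$ and $\limsup_j\pi_\#\sigma_j(Q)<2\rho_*\LL^m(Q)$;
\item $\dist(\cdot,\pi(E_j))\to0$ uniformly on $3Q$;
\item $\sigma_j(\pi^{-1}(3Q)\setminus E_j)\to0$;
\item the density of the absolutely continuous part of $\pi_\#\sigma_j$ is at least $2\rho_*$ at $\LL^m$-almost every point of $\pi(E_j)$;
\item if along a subsequence $y_j\in E_j\cap\pi^{-1}(3Q)$, $t_j\to0$ and $(\sigma_j\llcorner E_j^c)_{y_j,t_j}\rightharpoonup0$, then along a further subsequence $(\sigma_j)_{y_j,t_j}\rightharpoonup\nu\in\K$ and $(E_j-y_j)/t_j\to\supp\nu$.
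\end{enumerate}
\end{definition}

\begin{remark}\label{rescaled}
Let $\mu$ be perforated, let $\sigma_j=\mu_{x_j,R_j}$ be any rescalings of it, and let $E_j=\supp\sigma_j$. Then (S3) is trivial, (S4) is Lemma \ref{double}, and (S5) follows from Proposition \ref{basic}. So only (S1) and (S2) have to be checked.
\end{remark}

\begin{theorem}\label{selection}
Let $(\sigma_j,E_j)$ be a test sequence over $Q$. Along a subsequence there are $p_j\in E_j$ and $t_j\to0$ such that $\dist(\pi p_j,Q)\to0$ and $(\sigma_j)_{p_j,t_j}$ converges to a perforated measure.
\end{theorem}

\begin{proof}
\emph{Step 1: choice of the hole.} Let $\tau_j$ and $\beta_j$ be the restrictions to $3Q$ of $\pi_\#\sigma_j$ and of $\pi_\#(\sigma_j\llcorner E_j^c)$. Let $\delta_j:=\dist(\cdot,\pi(E_j))$. Choose $\lambda'<\lambda<2\rho_*$ such that $\tau_j(Q)\le\lambda'\LL^m(Q)$ for large $j$.

Let $G_j$ be the set of $x\in Q$ such that $\tau_j(Q')\le\lambda\LL^m(Q')$ for every dyadic subcube $Q'$ of $Q$ containing $x$. The maximal cubes that violate this inequality are disjoint, so
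$$\LL^m(G_j)\ge(1-\lambda'/\lambda)\LL^m(Q).$$
By differentiation along dyadic cubes and (S4), we have $\delta_j>0$ almost everywhere on $G_j$.

Consider the maximal function $\mathcal{M}\tau(x):=\sup_rr^{-m}\tau(U_r(x))$ and the integral of Marcinkiewicz type (compare \cite[Chapter I]{Stein})
$$I_j(x):=\int_{\{w\in3Q\,:\,|w-x|\ge\delta_j(w)/2\}}\frac{\delta_j(w)}{|w-x|^{m+1}}\,dw.$$
Fubini's theorem gives $\int I_j\le C\LL^m(3Q)$. We combine this with the weak $(1,1)$ inequality for $\mathcal{M}$, (S1) and (S3). There is a $T$ such that for all large $j$ we can find $x_j\in G_j$ with $t_j:=\delta_j(x_j)>0$ and
\begin{equation}\label{choice}
\mathcal{M}\tau_j(x_j)\le T,\qquad I_j(x_j)\le T,\qquad\mathcal{M}\beta_j(x_j)\le\beta_j(3Q)^{1/2}\to0.
\end{equation}
By (S2), $t_j\to0$. Put $\tilde\sigma_j:=(\sigma_j)_{x_j,t_j}$ and $\tilde E_j:=(E_j-x_j)/t_j$. Then $\dist(0,\pi(\tilde E_j))=1$, and for every $R>0$
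\begin{equation}\label{cyl}
\limsup_j\pi_\#\tilde\sigma_j(U_R)\le TR^m,\qquad\tilde\sigma_j(\pi^{-1}(U_R)\setminus\tilde E_j)\to0.
\end{equation}

\emph{Step 2: the limit consists of finitely many uniform measures.} A \emph{branch} is a sequence $y_j\in\tilde E_j$, defined along a subsequence, such that $\pi y_j$ is bounded. At least one branch exists. Given a branch, let $v_j:=y_j-\pi y_j\in\ker\pi$. By \eqref{cyl} and (S5), along a subsequence
$$(\tilde\sigma_j)_{v_j,1}\rightharpoonup\nu\in\K\qquad\text{and}\qquad\tilde E_j-v_j\to\supp\nu.$$
Suppose that $y^1_j,\dots,y^N_j$ are branches along a common subsequence, that their mutual distances tend to infinity, and that $\nu^1,\dots,\nu^N$ are the corresponding limits. Then
\begin{equation}\label{lsc}
\sum_{i=1}^N\pi_\#\nu^i(A)\le\liminf_j\pi_\#\tilde\sigma_j(A)\qquad\text{for every open }A\subseteq\R^m.
\end{equation}
Since $\nu^i(U_R)\ge cR^m$ for large $R$, \eqref{cyl} and \eqref{lsc} give $N\le T/c$. We fix a subsequence and a family of branches for which $N$ is as large as possible.

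By \eqref{cyl} and \eqref{lsc}, each $\nu^i$ satisfies (a). By maximality, every branch has a subsequence that stays at bounded distance from one of the $y^i_j$. Hence
$$\pi(\tilde E_j)\to F:=\bigcup_{i=1}^N\pi(\supp\nu^i).$$
In particular $\dist(0,F)=1$, so each $\nu^i$ satisfies (b).

\emph{Step 3: one of the limits satisfies (c).} Let $\delta:=\dist(\cdot,F)$. The integral $I_j$ is invariant under rescaling, and $\dist(w,\pi(\tilde E_j))\le1+|w|\le2|w|$ for $|w|\ge1$. So \eqref{choice} and Fatou's lemma give
$$\int_{|w|>1}\delta(w)|w|^{-m-1}\,dw\le T.$$
Since $\delta$ is $1$-Lipschitz, this forces $\delta(w)=o(|w|)$ as $|w|\to\infty$. Using the bound on $|y|$ in Lemma \ref{double}, we deduce that
\begin{equation}\label{cover}
\bigcup_{i=1}^N\pi(\supp\nu^i_\infty)=\R^m.
\end{equation}

For each $k\ge0$ consider the dyadic cube containing $x_j$ whose side lies in $[2^kt_j,2^{k+1}t_j)$. After rescaling, and along a diagonal subsequence, these cubes converge to a closed cube $Q_k\ni0$ with side in $[2^k,2^{k+1}]$. Since $x_j\in G_j$, inequality \eqref{lsc} gives $\sum_i\pi_\#\nu^i(\mathrm{int}\,Q_k)\le\lambda\LL^m(Q_k)$. If $Q_\infty$ is a limit point of the cubes $2^{-k}Q_k$, then
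$$\sum_{i=1}^N\pi_\#\nu^i_\infty(\mathrm{int}\,Q_\infty)\le\lambda\LL^m(Q_\infty).$$
Apply Proposition \ref{parity} to the measures $\nu^i_\infty$. There is a point $w$, belonging to all the corresponding sets $O$, at which the sum of the densities is at most $\lambda$. By \eqref{cover}, $w\in\pi(\supp\nu^i_\infty)$ for some $i$. By Proposition \ref{parity}(i) and (ii), this $\nu^i$ satisfies (c) on a neighbourhood of $w$, with any constant between $\lambda$ and $2\rho_*$.

Finally let $p_j:=x_j+t_jy^i_j$. Along a subsequence, $(\sigma_j)_{p_j,t_j}$ converges to a translate of $\nu^i$.
\end{proof}

\section{There are no perforated measures}\label{s:none}

This section proves Theorem \ref{T:none}. We argue by contradiction and assume that perforated measures exist. By Lemma \ref{macaulay}, some of them are \emph{maximal}, in the sense that $h_\mu$ is maximal among perforated measures. Proposition \ref{hilbert} then gives the following principle.

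\begin{quote}
If $\mu$ is maximal and $\mu_{p_j,r_j}$ converges to a perforated measure $\nu$, then $h_\nu=h_\mu$. In particular $\nu$ is maximal, and all the conclusions of Proposition \ref{hilbert} hold.
\end{quote}

In Subsection \ref{ss:cylinder} we find a maximal measure whose ideal is invariant under an $m$-plane. In Subsection \ref{ss:flat} we show that such a measure is flat. Constants may now depend on the measure.

\subsection{Reduction to a cylinder}\label{ss:cylinder}

\begin{proposition}\label{cylinder}
There are a maximal perforated measure $\nu$ and an $m$-plane $V$ such that $\nu_\infty=\mu_V$ and $\I(\nu)$ is invariant under translations by $V$.
\end{proposition}

\begin{proof}
Let $\mu$ be maximal and let $W$ be as in Definition \ref{perforated}(c). We use the coordinates of Lemma \ref{coordinates} for the ideal $\I(\mu)$. Thus $\I(\mu_{p,r})$ has coordinates $r^{-w_a}t_a(p)$, where the $t_a$ are polynomials. The $t_a$ of weight one form an affine map $\ell(p)=\ell(0)+Lp$. Let $V:=\ker L$. After translating $\mu$, we may assume that $|\ell|$ attains its minimum at $0$. Then $\ell(0)$ is orthogonal to the range of $L$, and so
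\begin{equation}\label{distV}
\dist(p,V)\le C|Lp|\le C|\ell(p)|.
\end{equation}

Let $Q$ be any cube with $\overline{3Q}\subset W$, and let $R_j\to\infty$. By Lemma \ref{double}, the supports of the measures $\mu_{0,R_j}$ are uniformly bounded above $3Q$. So (S1) and (S2) follow from (c) and from the convergence of $\mu_{0,R_j}$ and of its support. By Remark \ref{rescaled} and Theorem \ref{selection}, along a subsequence there are $p_j\in\supp\mu$ and $r_j=o(R_j)$ such that
$$\mu_{p_j,r_j}\text{ converges to a perforated measure},\qquad p_j/R_j\to e,\qquad\pi e\in\overline Q.$$
By maximality and Lemma \ref{coordinates}(i), the coordinates $r_j^{-w_a}t_a(p_j)$ converge. In particular $|\ell(p_j)|\le Cr_j$, and \eqref{distV} gives
\begin{equation}\label{near}
\dist(p_j,V)\le Cr_j,\qquad e\in V.
\end{equation}

Since $Q$ was arbitrary, $\pi(V)$ is dense in $W$, and hence $\pi(V)=\R^m$. On the other hand, $\supp\mu_\infty=Z(\I(\mu)^*)$ is an $m$-dimensional cone which is invariant under $V$, by Lemma \ref{coordinates}(iii). Therefore $\dim V=m$ and $\supp\mu_\infty=V$, that is, $\mu_\infty=\mu_V$.

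We now choose $Q$ with more care. Consider those restrictions $t_a|_V$ that are not identically zero. As $\pi|_V$ is an isomorphism, we can choose $Q$ so that none of their leading forms vanishes on $V\cap\pi^{-1}(\overline Q)$. Take $p_j$, $r_j$, $e$ as above, and let $x_j$ be the point of $V$ nearest to $p_j$. By \eqref{near}, $x_j/R_j\to e$, and along a subsequence $\mu_{x_j,r_j}$ converges to a perforated measure $\nu$. This measure is maximal and $\I(\nu)^*=\I(\mu)^*$, so $\nu_\infty=\mu_V$.

Fix $v\in V$. If $t_a|_V\not\equiv0$, its leading form does not vanish at $e$, and since $r_j=o(R_j)$ we get
$$t_a(x_j+r_jv)/t_a(x_j)\to1.$$
So for every $a$ the sequences $r_j^{-w_a}t_a(x_j+r_jv)$ and $r_j^{-w_a}t_a(x_j)$ have the same limit. As $\mu_{x_j+r_jv,r_j}\rightharpoonup\nu_{v,1}$, these limits are the coordinates of $\I(\nu_{v,1})$ and of $\I(\nu)$ respectively. By Lemma \ref{coordinates}(i), the two ideals coincide.
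\end{proof}

\subsection{The cylinder is a plane}\label{ss:flat}

\textbf{From now on $\mu$ denotes the measure given by Proposition \ref{cylinder}.} We write
$$Z:=Z(\I(\mu))=V+Z_0,\qquad Z_0\subseteq V^\perp.$$
The set $Z_0$ is compact. Indeed, if $z_j\in Z_0$ and $|z_j|\to\infty$, every limit point of $z_j/|z_j|$ lies in $Z(\I(\mu)^*)\cap V^\perp=\{0\}$, which is absurd. By Definition \ref{perforated}(c) we have $\rho(V)<2\rho_*$. Moreover,
\begin{equation}\label{net}
\sup_{x\in Z}\dist(x,\supp\mu)<\infty.
\end{equation}
Otherwise, take $x_j\in Z$ with $d_j:=\dist(x_j,\supp\mu)\to\infty$. A limit point of $\mu_{x_j,d_j}$ would be a uniform measure supported in $V\setminus U_1$, against Proposition \ref{analytic}(iii).

The identity $D^\mu_s=1$ is known only on $\supp\mu$. The next proposition extends it asymptotically to the whole cylinder.

\begin{proposition}\label{asymptotic}
For every $K>0$ we have $\sup_Z|D^\mu_s-1|=O(s^{-K})$ as $s\to\infty$ through exact scales.
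\end{proposition}

\begin{proof}
Suppose that there are exact scales $s_j\to\infty$ and points $x_j\in Z$ with $|D^\mu_{s_j}(x_j)-1|\ge s_j^{-K}$. Let $R_j:=s_j^{1/2}$. By \eqref{net} and Proposition \ref{analytic}, $\mu_{x_j,R_j}\rightharpoonup\mu_V$. The supports of these measures lie within distance $C/R_j$ of $V$, and $\rho(V)<2\rho_*$. So they form a test sequence over any cube. By Theorem \ref{selection}, along a subsequence there are $p_j\in\supp\mu$ and $r_j\le R_j$ such that
$$|p_j-x_j|\le CR_j,\qquad\mu_j:=\mu_{p_j,r_j}\rightharpoonup\nu,$$
with $\nu$ perforated. By maximality, $\I(\nu)^*=\I(\mu)^*$.

Fix an integer $k\geq 2K$. By \eqref{split} in the appendix, a single subspace $\N_{\le k}\subseteq\PP_{\le k}$ is a complement of $\I(\nu)_{\le k}$ and of all the spaces $\I(\mu_j)_{\le k}$. Let $q_j$ be the Taylor polynomial of degree $k$ at $0$ of $y\mapsto D^\mu_{s_j}(p_j+r_jy)-1$. Let $b_j\in\N_{\le k}$ be such that $q_j-b_j\in\I(\mu_j)$. By Proposition \ref{basic}(ii),
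\begin{equation}\label{taylor}
|D^\mu_{s_j}(p_j+r_jy)-1-b_j(y)|\le C(r_j|y|/s_j)^{k+1}\qquad\text{for }y\in Z(\I(\mu_j)).
\end{equation}
Since $s_j$ is exact, this gives $|b_j(y)|\le C(r_j|y|/s_j)^{k+1}$ on $\supp\mu_j$.

No non-zero element of $\N_{\le k}$ vanishes on $\supp\nu$. Hence evaluation at a suitable finite subset of $\supp\nu$ is injective on $\N_{\le k}$. Approximating these points by points of $\supp\mu_j$, we find that the coefficients of $b_j$ are $O((r_j/s_j)^{k+1})$.

Now apply \eqref{taylor} at $y_j:=(x_j-p_j)/r_j$, which lies in $Z(\I(\mu_j))$. Since $r_j(1+|y_j|)\le CR_j$, we obtain
$$|D^\mu_{s_j}(x_j)-1|\le C\Big(\frac{r_j}{s_j}\Big)^{k+1}(1+|y_j|)^{k}+C\Big(\frac{r_j|y_j|}{s_j}\Big)^{k+1}\le C\Big(\frac{R_j}{s_j}\Big)^{k+1}=Cs_j^{-(k+1)/2}.$$
This contradicts the choice of $s_j$ and $x_j$.
\end{proof}

The last step records how the mass of $\mu$ is distributed in the directions normal to $V$. A related device is used for the Gaussian kernel in \cite{Pigati}.

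\begin{proof}[Proof of Theorem \ref{T:none}]
Write $y=y^\top+y^\perp$ according to $\R^n=V\oplus V^\perp$, and let $S_R:=\{y:|y^\top|<R\}$. Let $\eta_R$ be the image of $\mu\llcorner S_R/\mu_V(S_R)$ under $y\mapsto y^\perp$. These measures are supported in $Z_0$, and their mass tends to $1$ because $\mu_\infty=\mu_V$. Along some sequence $R\to\infty$ they converge to a probability measure $\eta$ on $Z_0$. Define
$$f(z):=\theta(V)\int_V\psi(v+z)\,d\HH^m(v),\qquad z\in V^\perp.$$
The function $f$ extends holomorphically to a strip, $f(0)=1$, and $f(z)\to0$ as $|z|\to\infty$.

Fix $z\in Z_0$ and $s>0$. By Fubini's theorem,
$$\int_{V\cap S_R}D^\mu_s(x+z)\,d\HH^m(x)=\int\Big[s^{-m}\int_{V\cap S_R}\psi\Big(\frac{y-x-z}{s}\Big)d\HH^m(x)\Big]d\mu(y).$$
By the decay of $\psi$, the bracket differs from $\theta(V)^{-1}f((y^\perp-z)/s)\chi_{S_R}(y)$ by at most $C_s(1+\dist(y,\partial S_R))^{-2}$, and by at most $C_sR^m|y|^{-n-1}$ outside $S_{2R}$. Since $\supp\mu\subseteq V+Z_0$, Proposition \ref{basic}(i) gives $\mu(S_{i+1}\setminus S_i)\le C(1+i)^{m-1}$. So the total error is $O(R^{m-1})$. Dividing by $\HH^m(V\cap S_R)$, we see that the mean of $D^\mu_s$ over $z+(V\cap S_R)$ converges to $F_z(1/s)$, where
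$$F_z(t):=\int f(t(w-z))\,d\eta(w).$$

The function $F_z$ is analytic on $\R$. By Proposition \ref{asymptotic}, $F_z(t)-1=O(t^K)$ for every $K$, along a sequence of positive $t$ tending to $0$. Hence $F_z\equiv1$. Letting $t\to\infty$ gives $\eta(\{z\})=1$.

This holds for every $z\in Z_0$, so $Z_0$ is a single point $z$. By Proposition \ref{analytic}(iii), $\supp\mu=z+V$. Therefore $\pi(\supp\mu)=\R^m$, and $\mu$ is not perforated.
\end{proof}

\section{Conclusions}\label{s:conclusions}

We now prove the statements of the introduction. We shall use the Besicovitch--Federer theorem in the following form \cite[Theorem 18.1]{MattilaBook}: if $K$ is compact and purely $m$-unrectifiable and $\HH^m(K)<\infty$, then $\HH^m(\pi(K))=0$ for almost every orthogonal projection $\pi$ of rank $m$.

\begin{proof}[Proof of Theorem \ref{kernel}]
By Lemma \ref{growth}(i), which holds for every $\alpha>0$, the hypothesis implies that $\phi$ has finite upper $\alpha$-density almost everywhere. Hence $\phi\ll\HH^\alpha$ by \cite[Theorem 6.9]{MattilaBook}. This settles the case $\alpha\ge n$. Let $\alpha<n$, and suppose that for each $i\ge10$ the statement fails with $\epsilon=1/i$, for some measure $\phi_i$ and some sequence of scales.

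\emph{Step 1: normalisation.} If $\alpha$ is an integer, there is a Borel set of positive $\phi_i$-measure that meets every Lipschitz image of $\R^\alpha$ in a $\phi_i$-null set. In that case we work inside this set. After multiplying $\phi_i$ by a constant, we find a compact set $K_i$ of positive measure on which $|D^{\phi_i}_{r_k}-1|\le4/i$ for all $k\ge k_i$. By Lemma \ref{growth}(i), $\phi_i(U_r(x))\le Cr^\alpha$ for $x\in K_i$ and $r\le\varrho_i$, where $\varrho_i>0$ and $C$ does not depend on $i$.

Choose a point of $\supp(\phi_i\llcorner K_i)$. Restrict $\phi_i$ to the ball of radius $\varrho_i/2$ around it, and $K_i$ to the concentric closed ball of radius $\varrho_i/4$. The growth bound now holds for all $r$, and $D^{\phi_i}_s$ changes on $K_i$ by $O(s^{n+1-\alpha})$ as $s\to0$. After a dilation we may therefore assume that:
\begin{enumerate}[label=(\Roman*)]
\item $\phi_i(U_r(x))\le Cr^\alpha$ for all $x\in K_i$ and $r>0$;
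\item every interval $[r,\Lambda r]\subset(0,1]$ contains an $s$ such that $|D^{\phi_i}_s-1|\le5/i$ on $K_i$.
\end{enumerate}
As in Proposition \ref{basic}, it follows that
\begin{equation}\label{lower}
\phi_i(U_r(x))\ge cr^\alpha\qquad\text{for }x\in K_i\text{ and }r\le1.
\end{equation}

\emph{Step 2: the blowup family.} Call a sequence $(i_j,x_j,t_j)$ \emph{good} if $i_j\to\infty$, $x_j\in K_{i_j}$, $t_j\to0$ and
$$(\phi_{i_j}\llcorner K_{i_j}^c)_{x_j,t_j}\rightharpoonup0.$$
Good sequences exist, because $\phi_i$-almost every point of $K_i$ is a point of $\phi_i$-density one for $K_i$.

By (I), a good sequence has a subsequence along which $(\phi_{i_j})_{x_j,t_j}$ converges to some $\nu$. By \eqref{lower} and goodness, $(K_{i_j}-x_j)/t_j\to\supp\nu$. By (II) and Lemma \ref{growth}(iii), $\nu$ is uniform. Let $\K$ be the set of all translates of such limits. A sequence remains good if we multiply $t_j$ by a constant, or move $x_j$ by $O(t_j)$ inside $K_{i_j}$. So $\K$ is invariant under dilations, and each of its elements whose support contains $0$ is itself the limit along a good sequence. A diagonal argument now shows that $\K$ is closed under non-zero limits. Thus $\K$ is a blowup family.

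By Proposition \ref{analytic}, $\alpha$ is an integer $m$ and $\K$ contains a flat measure $\mu_{V_0}$.

\emph{Step 3: the contradiction.} By \eqref{lower}, $\HH^m\llcorner K_i\le C\phi_i$. Hence $K_i$ has finite $\HH^m$-measure and is purely $m$-unrectifiable. We can therefore choose a projection $\pi$ which is injective on $V_0$ and satisfies $\LL^m(\pi(K_i))=0$ for all $i$. Then $\rho_*<\infty$. Let $\mu_V\in\K$ be such that $\rho(V)=\rho_*$, and take a good sequence along which $(\phi_{i_j})_{x_j,t_j}\rightharpoonup\mu_V$.

Fix a cube $Q$ and an $M$ such that $V\cap\pi^{-1}(\overline{3Q})\subset U_{M/2}$. Put
$$\sigma_j:=(\phi_{i_j})_{x_j,t_j}\llcorner\overline{U_M},\qquad E_j:=\overline{U_M}\cap(K_{i_j}-x_j)/t_j.$$
We check that this is a test sequence over $Q$. Condition (S1) holds because $\limsup_j\pi_\#\sigma_j(Q)\le\rho_*\LL^m(Q)$. Condition (S2) follows from the convergence of the rescaled sets to $V$, and (S3) from goodness. Condition (S4) is empty, since $\pi(E_j)$ is null. Finally, for large $j$ the points of $E_j$ above $3Q$ lie in $U_{3M/4}$. So a sequence as in (S5) corresponds to a good sequence, and (S5) follows from Step 2.

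Theorem \ref{selection} now produces a perforated measure, which contradicts Theorem \ref{T:none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By restricting $\phi$ to open balls we may assume that it is finite. The kernel $\psi=e^{-P}$ is admissible, since $\mathrm{Re}\,P(x+i\xi)\ge c|x|^d-C$ for $|\xi|\le1$. We have
$$D^\phi_r(x)=\int_0^\infty e^{-t}\,r^{-\alpha}\phi(B_{rt^{1/d}}(x))\,dt.$$
If $\Theta^{*\alpha}(\phi,x)$ is finite, the integrand is bounded by $C_xt^{\alpha/d}e^{-t}$. By Fatou's lemma, all limit points of $D^\phi_r(x)$ as $r\to0$ lie between $\Gamma(1+\alpha/d)\Theta^\alpha_*(\phi,x)$ and $\Gamma(1+\alpha/d)\Theta^{*\alpha}(\phi,x)$. Theorem \ref{kernel} with $r_k=2^{-k}$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Polynomial norms are dense among all norms \cite[Theorem 3.1]{AKH}. Let $\|\cdot\|_0$ be a polynomial norm, and let $\epsilon$ be the smallest of the constants given by Theorem \ref{main} for $\alpha=1,\dots,n$. Choose $\delta>0$ with $(1+\delta)^{2n}\le1+\epsilon$, and consider a norm such that $(1+\delta)^{-1}\|\cdot\|_0\le\|\cdot\|\le(1+\delta)\|\cdot\|_0$. If a non-zero $\phi$ has positive and finite $m$-density for $\|\cdot\|$, then $m\le n$, and its upper and lower densities for $\|\cdot\|_0$ have ratio at most $(1+\delta)^{2m}$. So $\phi$ is rectifiable. The last assertion holds because the $\ell^p$ norm depends continuously on $p$.
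\end{proof}

\begin{remark}\label{sharp}
Analyticity cannot be replaced by smoothness in Theorem \ref{kernel}. Let $\phi$ be the natural probability measure on the Cantor set obtained from $[0,1]$ by keeping, at each step, the first and the last fifth of every interval. Let $\alpha=\log2/\log5$. If $\psi$ equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$, then $D^\phi_{5^{-k}}=1$ on $\supp\phi$ for every $k\geq 0$.
\end{remark}

\appendix
\section{Ideals with prescribed leading forms}\label{s:algebra}

This appendix contains two standard facts of commutative algebra, in the form in which they are used in Section \ref{s:none}.

\begin{lemma}\label{macaulay}
For any non-empty family of ideals $\J$, the corresponding set of functions $k\mapsto\dim\J_{\le k}$ has a maximal element for the pointwise order.
\end{lemma}

\begin{proof}
The number $\dim\J_{\le k}$ is the dimension of the degree $k$ part of the homogenisation of $\J$, which is a homogeneous ideal in $n+1$ variables. For each $k$ take that many monomials of degree $k$, starting from the largest in the lexicographic order. By Macaulay's theorem \cite{Macaulay}, see also \cite[Section 4.2]{BrunsHerzog}, these monomials span an ideal. A strictly increasing sequence of functions would thus give a strictly increasing chain of ideals, which is impossible in a Noetherian ring.
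\end{proof}

Let $\G$ be a homogeneous ideal, generated in degrees at most $k_0$. Choose a complement $\N_k$ of $\G_k$ in $\PP_k$, and let $\N_{\le k}:=\bigoplus_{i\le k}\N_i$. By induction on $k$, every ideal $\J$ with $\J^*=\G$ satisfies
\begin{equation}\label{split}
\PP_{\le k}=\J_{\le k}\oplus\N_{\le k}.
\end{equation}
Hence each $g\in\G_k$ has a unique \emph{lift}
$$\hat g=g+\sum_{i<k}T_{k,i}\,g\in\J,$$
where the maps $T_{k,i}:\G_k\to\N_i$ are linear. Fix bases of these spaces. The \emph{coordinates} of $\J$ are the finitely many entries $t_a$ of the matrices $T_{k,i}$ with $i<k\le k_0$. The \emph{weight} $w_a$ of an entry of $T_{k,i}$ is $k-i$.

\begin{lemma}\label{coordinates}
Let $\J$ be an ideal with $\J^*=\G$.
\begin{enumerate}[label=(\roman*)]
\item The coordinates determine $\J$, and they depend continuously on the subspaces $\J_{\le k}$, $k\le k_0$.
\item The coordinates of $\J_{p,r}$ are $r^{-w_a}t_a(p)$, where each $t_a(p)$ is a polynomial in $p$.
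\item The polynomials $t_a(p)$ of weight one form an affine map $\ell(p)=\ell(0)+Lp$, and $Z(\G)$ is invariant under translations by $\ker L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lifts of a system of homogeneous generators of $\G$ generate $\J$, by induction on the degree. The lift $\hat g$ is the component of $g$ in $\J_{\le k}$ for the splitting \eqref{split}. These two facts give (i).

If $\hat g$ is the lift of $g\in\G_k$ in $\J$, then $r^{-k}\hat g(r\,\cdot)$ is its lift in $\J_{0,r}$. This gives the dependence on $r$. The polynomial $\hat g(p+\cdot)\in\J_{p,1}$ has leading form $g$, and its coefficients are polynomials in $p$. To turn it into the lift of $g$, we subtract from it, for $i=k-1,\dots,0$ in turn, the lift in $\J_{p,1}$ of the $\G_i$-component of its current part of degree $i$. By induction on $k$, these lifts depend polynomially on $p$. This proves (ii).

The first of these subtractions shows that
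$$T_{k,k-1}(p)g=T_{k,k-1}(0)g+\Pi_{k-1}\partial_pg,$$
where $\Pi_{k-1}$ is the projection onto $\N_{k-1}$ along $\G_{k-1}$. So $\ell$ is affine, and $v\in\ker L$ if and only if $\partial_v\G_k\subseteq\G_{k-1}$ for all $k\le k_0$. For such $v$ the Leibniz rule gives $\partial_v\G\subseteq\G$. By Taylor's formula $\G$ is then invariant under translations along $v$, and so is $Z(\G)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKH} A. A. Ahmadi, E. de Klerk and G. Hall, \emph{Polynomial norms}, arXiv:1704.07462.
\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.
\bibitem{BH} A. Borel and A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961), 461--513.
\bibitem{BrunsHerzog} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.
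\bibitem{CGTW} E. Casey, M. Goering, T. Toro and B. Wilson, \emph{Rectifiability and tangents in a rough Riemannian setting}, arXiv:2311.00589.
\bibitem{DeLellis} C. De Lellis, \emph{Rectifiable sets, densities and tangent measures}, European Mathematical Society, Z\"urich, 2008.
\bibitem{DelNinMerlo} G. Del Nin and A. Merlo, \emph{Marstrand's density theorem for arbitrary norms in the plane}, arXiv:2508.15400.
\bibitem{Frisch} J. Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. 4 (1967), 118--138.
\bibitem{KP} B. Kirchheim and D. Preiss, \emph{Uniformly distributed measures in Euclidean spaces}, Math. Scand. 90 (2002), 152--160.
\bibitem{Lorent03} A. Lorent, \emph{Rectifiability of measures with locally uniform cube density}, Proc. London Math. Soc. (3) 86 (2003), 153--249.
\bibitem{Lorent07} A. Lorent, \emph{A Marstrand theorem for measures with polytope density}, Math. Ann. 338 (2007), 451--474.
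\bibitem{Macaulay} F. S. Macaulay, \emph{Some properties of enumeration in the theory of modular systems}, Proc. London Math. Soc. (2) 26 (1927), 531--555.
\bibitem{Marstrand61} J. M. Marstrand, \emph{Hausdorff two-dimensional measure in $3$-space}, Proc. London Math. Soc. (3) 11 (1961), 91--108.
\bibitem{Marstrand64} J. M. Marstrand, \emph{The $(\varphi,s)$ regular subsets of $n$-space}, Trans. Amer. Math. Soc. 113 (1964), 369--392.
\bibitem{Mattila75} P. Mattila, \emph{Hausdorff $m$ regular and rectifiable sets in $n$-space}, Trans. Amer. Math. Soc. 205 (1975), 263--274.
\bibitem{MattilaBook} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.
\bibitem{Merlo} A. Merlo, \emph{Geometry of $1$-codimensional measures in Heisenberg groups}, Invent. Math. 227 (2022), 27--148.
\bibitem{MerloMM} A. Merlo, \emph{Marstrand--Mattila rectifiability criterion for $1$-codimensional measures in Carnot groups}, arXiv:2007.03236.
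\bibitem{MMP} A. Merlo, M. Mourgoglou and C. Puliatti, \emph{On the density problem in the parabolic space}, arXiv:2211.04222.
\bibitem{Pigati} A. Pigati, \emph{Gaussian rigidity and width of measures, with an application to Preiss's theorem}, arXiv:2610.20385.
\bibitem{Preiss} D. Preiss, \emph{Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. (2) 125 (1987), 537--643.
\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem{Wilson} B. Wilson, \emph{Density properties of sets in finite-dimensional, strictly convex Banach spaces}, arXiv:2310.10031.
\end{thebibliography}

\end{document}
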